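\documentclass[a4paper,oneside,12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{cor}[definition]{Corollary}

\numberwithin{equation}{section}

\newcommand{\op}{\mathrm{op}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Fb}{\mathbb{F}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\jb}{\mathbf{j}}
\newcommand{\e}{\varepsilon}
\newcommand\norm[1]{\left\| #1 \right\|}
\newcommand\md[1]{\left| #1 \right|}

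\begin{document}

\title{A universal spectral gap for II$_1$ factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\M$ be a non-amenable II$_1$ factor and $N\geq 2$. We show that $\M$ contains unitaries $u_1,\dots,u_N$ such that
$$\Big\|\sum_{i=1}^N u_i \otimes (u_i^{\op})^* + u_i^*\otimes u_i^{\op}\Big\|_{\M\overline{\otimes}\M^{\op}} \leq \min\big\{(2-c)N,\ \sqrt N e^{C\sqrt{\log N}}\big\},$$
where $c,C>0$ are universal. The exponent $1/2$ is that of free Haar unitaries and is optimal. We also show that every full II$_1$ factor contains two unitaries with a universal spectral gap. In particular, ultraproducts of full II$_1$ factors are full.
\end{abstract}

\maketitle

\section{Introduction}

Von Neumann's problem asks whether non-amenability is always explained by the presence of a free group. The answer is negative for groups \cite{Ols80} and becomes positive in a measurable form \cite{GL09}. For a II$_1$ factor $(\M,\tau)$, the free group is replaced by $L(\Fb_N)$, and Cadilhac and Collins \cite{CC22} turned the question into an extremal problem. For $N\geq2$, set
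$$\rho_N(\M):=\inf_{u_1,\dots,u_N\in\U(\M)}\norm{\sum_{i=1}^N u_i \otimes (u_i^{\op})^* + u_i^*\otimes u_i^{\op}}_{\M\overline{\otimes}\M^{\op}}.$$
The norm above is never smaller than Kesten's value $2\sqrt{2N-1}$ \cite{Kes59,Pis97}, and by \cite{CC22} equality holds exactly for free Haar unitaries. Thus $L(\Fb_N)$ embeds in $\M$ if and only if the infimum equals $2\sqrt{2N-1}$ and is attained.

At the other end, Connes \cite{Con76} proved that $\M$ is amenable if and only if $\rho_N(\M)=2N$ for every $N$. For a non-amenable factor, this gives some gap below $2N$ for some $N$, both depending on $\M$. We show that two unitaries suffice, that the gap is universal, and that the infimum always has the same growth exponent as in a free group factor.

\begin{theorem}\label{main}
There are universal constants $c,C>0$ such that, for every non-amenable II$_1$ factor $\M$ and every $N\geq2$,
$$\rho_N(\M)\leq \min\big\{(2-c)N,\ \sqrt N e^{C\sqrt{\log N}}\big\}.$$
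\end{theorem}

The method also applies to Connes' spectral gap theorem. Recall that $\M$ has \emph{property $\Gamma$} if each of its finite subsets commutes, up to an arbitrarily small error in $\norm{\cdot}_2$, with a unitary of trace zero. Otherwise, we call $\M$ \emph{full}. The \emph{McDuff property} is defined in the same way, using two anticommuting self-adjoint unitaries. Separability is assumed only where it is stated.

\begin{theorem}\label{full}
There is a universal constant $C$ such that every full II$_1$ factor $\M$ has the following properties.
\begin{enumerate}
\item There are $u_1,u_2\in\U(\M)$ such that, for all $x\in\M$,
$$\norm{x-\tau(x)}_2\leq C\big(\norm{[u_1,x]}_2+\norm{[u_2,x]}_2\big).$$
\item For every $N\geq2$, there are $u_1,\dots,u_N\in\U(\M)$ such that, whenever $\tau(x)=0$,
$$\Big\|\sum_{i=1}^N u_ixu_i^*\Big\|_2\leq \sqrt N e^{C\sqrt{\log N}}\norm{x}_2.$$
\end{enumerate}
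\end{theorem}

The first assertion has a version for arbitrary factors, in which two unitaries control the distance to the almost central elements.

\begin{theorem}\label{central}
There is a universal constant $C$ with the following property. For every II$_1$ factor $\M$, finite set $F\subset\M$ and $\delta>0$, there are $u_1,u_2\in\U(\M)$ and a unital trace-preserving completely positive map $\Phi:\M\to\M$ such that, for $x\in\M$ and $a\in F$,
$$\norm{[\Phi(x),a]}_2\leq\delta\norm{x}_2,\qquad \norm{x-\Phi(x)}_2\leq C\big(\norm{[u_1,x]}_2+\norm{[u_2,x]}_2\big)+\delta\norm{x}_2.$$
\end{theorem}

Consequently, three classical properties can be tested on pairs of unitaries, at one fixed precision.

\begin{cor}\label{cor:test}
There is a universal $\e_0>0$ such that a II$_1$ factor with separable predual:
\begin{enumerate}
\item is hyperfinite if every pair of its unitaries lies within $\e_0$ of a finite-dimensional unital $*$-subalgebra,
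\item has property $\Gamma$ if every pair of its unitaries commutes up to $\e_0$ with a unitary of trace zero,
\item is McDuff if every pair of its unitaries commutes up to $\e_0$ with two anticommuting self-adjoint unitaries.
\end{enumerate}
All errors are measured in $\norm{\cdot}_2$.
\end{cor}

\begin{cor}\label{cor:ultra}
Let $\omega$ be a free ultrafilter on $\mathbb N$ and let $\M_n,\M,\N$ be II$_1$ factors with separable predual.
\begin{enumerate}
\item If every $\M_n$ is full, then $\prod_\omega\M_n$ is full. If no $\M_n$ is McDuff, then $\prod_\omega\M_n$ is not McDuff.
\item If $\M$ and $\N$ have isomorphic ultrapowers and $\M'\cap\M^\omega$ is a factor, then $\N'\cap\N^\omega$ is a factor.
\end{enumerate}
\end{cor}

Some comments will place these statements in context. Firstly, Theorem \ref{main} has no analogue for group elements. For every $N$, there are Golod--Shafarevich groups whose $N$-generated subgroups are all finite, and Golod--Shafarevich groups are non-amenable (see \cite{Ers12}). Results that improve the spectral radius by changing the generating set, such as \cite{Tho15,JMRW22}, start from a given set with a given gap, and their bounds depend on both. Removing this dependence is our main task. Secondly, the recent solution of the generator problem \cite{OAI26} shows that every II$_1$ factor with separable predual is generated by two unitaries. That statement provides no universal gap, and we do not use it. Thirdly, property $\Gamma$ and the McDuff property are axiomatizable in continuous logic \cite{FHS14}. Corollary \ref{cor:test} shows that their negations are axiomatizable too, which to our knowledge was open. Corollary \ref{cor:ultra}(2) was known for McDuff factors satisfying a uniform version of the hypothesis \cite{GJKP25}. Finally, we do not determine whether $\rho_N(\M)$ equals $2\sqrt{2N-1}$ for every non-amenable $\M$, and our construction does not produce an embedding of $L(\Fb_2)$.

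Section \ref{sec:approach} restates the problem for bimodules and explains the argument. Section \ref{sec:bound} proves the central estimate, a universal bound on the number of unitaries needed to witness a spectral gap. The results above are deduced from it in Section \ref{sec:main}.

\section{A spectral gap approach}\label{sec:approach}

\subsection{Reformulation of Theorems \ref{main} and \ref{full}}

Let $\Hc$ be a Hilbert $\M$-bimodule, and let $\Hc_0$ be the orthogonal complement of its central vectors. For a tuple $x=(x_1,\dots,x_n)$ in $\M$ and $\xi\in\Hc$, set
$$\md{\xi}_x:=\Big(\frac1n\sum_{j=1}^n\norm{x_j\xi-\xi x_j}^2\Big)^{1/2}.$$
This is a seminorm in each of $\xi$ and $x$, and $\md{\xi}_x\leq2\norm{\xi}\max_j\norm{x_j}$. For a tuple $u$ of unitaries, define
$$\gamma(u):=\inf\{\md{\xi}_u:\xi\in\Hc_0,\ \norm{\xi}=1\},\qquad T_u\xi:=\frac1n\sum_{j=1}^n u_j\xi u_j^*.$$
The norm $\norm{T_u}$ is always taken on $\Hc_0$. We say that $\Hc$ has a \emph{spectral gap} if $\gamma(u)>0$ for some $u$. Note that
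\begin{equation}\label{eq:T}
\md{\xi}_u^2=2\norm{\xi}^2-2\operatorname{Re}\langle T_u\xi,\xi\rangle.
\end{equation}

Throughout, $\Hc(\M)$ stands for either the standard bimodule $L^2(\M)$ or the coarse bimodule $L^2(\M)\otimes L^2(\M)$, the same choice being made for all the factors in a given argument. The coarse bimodule has no non-zero central vector.

\begin{theorem}\label{thm:main2}
There are universal constants $c,C>0$ such that, if $\Hc(\M)$ has a spectral gap, then:
\begin{enumerate}
\item some pair $u$ of unitaries satisfies $\gamma(u)\geq c$,
\item for every $N\geq2$, some $N$-tuple $u$ of unitaries satisfies $\norm{T_u}\leq N^{-1/2}e^{C\sqrt{\log N}}$.
\end{enumerate}
\end{theorem}

\begin{lemma}
Theorem \ref{thm:main2} implies Theorems \ref{main} and \ref{full}.
\end{lemma}

\begin{proof}
If $\M$ is full, then $L^2(\M)$ has a spectral gap by \cite[Theorem 2.1]{Con76}, or by Corollary \ref{cor:Gamma} below. Theorem \ref{full} follows.

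On the coarse bimodule, $T_u=\frac1n\sum_j u_j\otimes(u_j^{\op})^*$. If $\M$ is not amenable, then $\norm{T_u}<1$ for some $u$ (\cite{Con76}, \cite[Lemma 2.2]{Haa85}), so there is a spectral gap. Assertion (2) then gives the second bound of Theorem \ref{main}, after increasing $C$.

Let $u$ be the pair given by (1) and put $a=2(T_u+T_u^*)$. By \eqref{eq:T}, $a\leq4-2c^2$. Each moment of $a$ for the faithful trace $\tau\otimes\tau^{\op}$ is a sum of terms $\md{\tau(w)}^2$, with $w$ a word in $u_1^{\pm1},u_2^{\pm1}$. In particular, the odd moments are non-negative, so $\norm{a}$ belongs to the spectrum of $a$. Hence $\rho_2(\M)\leq4-2c^2$. Repeating this pair gives $\rho_N(\M)\leq2N-2c^2\lfloor N/2\rfloor\leq(2-2c^2/3)N$.
\end{proof}

\subsection{Outline of the argument}

Fix a large universal integer $r$ and ask whether every $r$-tuple in $\M$ is close to a block diagonal tuple with many blocks. Either answer is useful.

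If some $r$-tuple is not, we cut it into blocks for as long as this is cheap. A corner of definite size survives, and on this corner the tuple satisfies a Cheeger inequality. This yields a universal gap. Maximality arguments of this kind are familiar for expander graphs, and were used for full factors by Marrakchi \cite{Mar19}.

If every $r$-tuple is close to being block diagonal, we start from any $n$ unitaries with a gap and divide them into groups of $r$. A block diagonal group occupies few matrix entries, so it can be stored in a single matrix. This idea comes from work on the generator problem \cite{GP98,DSSW08}. We prove a metric version of it: each group can be replaced by three unitaries, and the gap decreases by a factor \emph{independent of $r$}. The gap can then be restored by multiplying the number of unitaries by another constant independent of $r$. For $r$ large, the net effect is to decrease $n$, and we can continue until $n<r$. This alternation is modelled on the zig-zag construction of expanders \cite{RVW02}.

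Once the number of unitaries is bounded independently of the factor, we may write $\M=M_k(\Cb)\otimes\N$ with $k$ as large as we like and apply the bound in $\N$. This leaves enough room to pass to two unitaries, and to reach the exponent $1/2$ by a matrix version of the product of Ben-Aroya and Ta-Shma \cite{BT11}.

\subsection{Notation and matrix subalgebras}

For a tuple $y=(y_1,\dots,y_n)$, we write $\norm{y}_2^2=\frac1n\sum_j\norm{y_j}_2^2$. Every self-adjoint contraction is the real part of a unitary. Hence, for every $n$-tuple $y$ of contractions, there is a $2n$-tuple $v$ of unitaries such that, in every bimodule,
\begin{equation}\label{eq:unitaries}
\md{\xi}_y\leq2\md{\xi}_v.
\end{equation}
Given an $n$-tuple $u$ of unitaries, let $u^\circ$ consist of $u$, $u^*$ and $2n$ copies of $1$. The operator $T_{u^\circ}$ is positive, and
\begin{equation}\label{eq:lazy}
\md{\xi}_u^2=4\langle(1-T_{u^\circ})\xi,\xi\rangle,\qquad\norm{T_{u^\circ}}=1-\gamma(u)^2/4.
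\end{equation}

Let $B\cong M_k(\Cb)$ be a unital subalgebra of $\M$, with matrix units $e_{ab}$ and normalized trace $\tr$. Then $\M=B\otimes\N$, where $\N=B'\cap\M$. Every $\M$-bimodule has the form $\Hc=L^2(B)\otimes\Kc$ for an $\N$-bimodule $\Kc$. We identify $\Kc$ with the space $1\otimes\Kc$ of $B$-central vectors. The orthogonal projection onto it is $P_B=\tr\otimes\mathrm{id}$, and $P_B\Hc_0=\Kc_0$. For $\eta\in\Kc$ and $x=\sum e_{ab}\otimes x_{ab}$,
\begin{equation}\label{eq:entries}
\norm{e_{11}\eta}^2=\norm{\eta e_{11}}^2=\frac1k\norm{\eta}^2,\qquad\norm{[x,\eta]}^2=\frac1k\sum_{a,b}\norm{[x_{ab},\eta]}^2.
\end{equation}
If $\Hc=\Hc(\M)$, then $\Kc$ is a finite multiple of $\Hc(\N)$. By \eqref{eq:unitaries} and \eqref{eq:entries}, a spectral gap therefore passes from $\Hc(\M)$ to $\Hc(\N)$.

We use the following theorem of Bordenave and Collins \cite{BC24}, which extends work of Hastings \cite{Has07}. Let $U_1,\dots,U_d$ be independent Haar distributed unitaries in $M_k(\Cb)$, with $d\geq2$ fixed. As $k\to\infty$, the norm of any $*$-polynomial in the operators $\Ad U_i$, restricted to the matrices of trace zero, converges in probability to the norm of the same polynomial in the generators of $C_r^*(\Fb_d)$. By \cite{Kes59,AO76}, we get, on these matrices,
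\begin{equation}\label{eq:BC}
\Big\|\sum_{i=1}^d\Ad U_i+\Ad U_i^*\Big\|\to2\sqrt{2d-1},\qquad\Big\|\sum_{i=1}^d\Ad U_i\Big\|\to2\sqrt{d-1}.
\end{equation}

\begin{lemma}\label{lem:expander}
There is a universal constant $\kappa$ such that every unital matrix subalgebra $B\subset\M$ contains a pair $b$ of unitaries satisfying, in every $\M$-bimodule,
$$\norm{\xi-P_B\xi}\leq\kappa\md{\xi}_b.$$
\end{lemma}

\begin{proof}
It suffices to consider the $B$-bimodule $L^2(B)$. For large $k$, use \eqref{eq:T} and the first limit in \eqref{eq:BC} with $d=2$. For each of the finitely many remaining $k$, take any two unitaries generating $M_k(\Cb)$.
\end{proof}

We call $b$ an \emph{expanding pair} of $B$. Adjoining it to a tuple in $\N$ shows that a spectral gap also passes from $\Hc(\N)$ to $\Hc(\M)$.

\section{A bound on the number of unitaries}\label{sec:bound}

\subsection{Overview of the section}

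Our aim here is the following statement.

\begin{prop}\label{prop:bound}
For every $\delta>0$, there is an integer $n(\delta)$ with the following property. If $\M$ is a II$_1$ factor and $\Hc(\M)$ has a spectral gap, then some $n(\delta)$-tuple $u$ of unitaries satisfies $\norm{T_u}\leq\delta$.
\end{prop}

The alternative described in Section \ref{sec:approach} rests on the next notion.

\begin{definition}
A tuple $x$ of contractions is \emph{$(k,\e)$-split} if there are projections $p_1,\dots,p_k\in\M$, of trace $1/k$ and with sum $1$, such that the tuple $x'_j=\sum_ap_ax_jp_a$ satisfies $\norm{x-x'}_2\leq\e$.
\end{definition}

There are four steps.
\begin{itemize}
\item Step 0: an error which is small in $\norm{\cdot}_2$ is controlled by one extra pair of unitaries.
\item Step 1: a block diagonal tuple is controlled by three unitaries.
\item Step 2: a gap can be increased at a cost linear in the length of the tuple.
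\item Step 3: a tuple which is not split produces a gap by itself.
\end{itemize}

\subsection{Step 0: absorbing small errors}

\begin{lemma}\label{lem:error}
For every $\delta>0$, there is $\e>0$ with the following property. Let $y$ be a tuple of any length such that $\norm{y_j}\leq2$ and $\norm{y}_2\leq\e$. Then there is a pair $b$ of unitaries such that, in every bimodule,
$$\md{\xi}_y\leq4\kappa\md{\xi}_b+\delta\norm{\xi}.$$
\end{lemma}

\begin{proof}
Choose an integer $\ell\geq36/\delta^2$ and put $\e=1/(2\ell)$. Let $g=\frac1n\sum_j(y_j^*y_j+y_jy_j^*)$, so that $0\leq g\leq8$ and $\tau(g)\leq\ell^{-2}$. The spectral projection of $g$ for $(1/\ell,\infty)$ has trace at most $1/\ell$. Choose a unital subalgebra $B\cong M_\ell(\Cb)$ such that $e_{11}$ dominates this projection. Then $g\leq1/\ell+8e_{11}$. For $\eta=P_B\xi$, \eqref{eq:entries} gives
$$\md{\eta}_y\leq\langle g\eta,\eta\rangle^{1/2}+\langle\eta g,\eta\rangle^{1/2}\leq6\ell^{-1/2}\norm{\eta}\leq\delta\norm{\xi}.$$
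If $b$ is an expanding pair of $B$, then $\md{\xi-\eta}_y\leq4\norm{\xi-\eta}\leq4\kappa\md{\xi}_b$.
\end{proof}

\subsection{Step 1: packing a block diagonal tuple}

We place the elements of the tuple on widely spaced diagonals of one self-adjoint matrix. Its operator norm may be large. However, the classical fourth moment estimate for lacunary series is enough to control its exponential.

\begin{lemma}\label{lem:pack}
There is a universal constant $C_1$ with the following property. Let $x=(x_1,\dots,x_r)$ be a tuple of contractions and let $k=5^{r+1}$. Assume that the $x_j$ commute with $k$ projections of trace $1/k$ and sum $1$. Then there is a triple $w$ of unitaries such that, in every bimodule,
$$\md{\xi}_x\leq C_1\md{\xi}_w.$$
\end{lemma}

\begin{proof}
Choose matrix units $(e_{ab})_{a,b\in\Zb/k\Zb}$ whose diagonal consists of the given projections, and let $B$ be their span. Put $\zeta=e^{2\pi i/k}$, $z=\sum_a\zeta^ae_{aa}$ and $\sigma=\sum_ae_{a+1,a}$. Then $z\sigma z^*=\zeta\sigma$, and $z$ commutes with each $x_j$.

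Let $J=\{\pm1,\dots,\pm r\}$. For $1\leq j\leq r$, set $n_{\pm j}=\pm5^j$, $y_j=\sigma^{n_j}x_j$ and $y_{-j}=y_j^*$. Define
$$h:=\frac1{\sqrt{2r}}\sum_{j\in J}y_j,\qquad v:=e^{ih/4}.$$
On the bimodule, consider $L_j=[y_j,\cdot\,]$ and $L=[h,\cdot\,]$. We have $\norm{L_j}\leq2$, the operator $L$ is self-adjoint, and $e^{iL/4}=\Ad v$.

Say that $\xi$ has degree $m\in\Zb/k\Zb$ if $z\xi z^*=\zeta^m\xi$. Vectors of different degrees are orthogonal, and $L_j$ adds $n_j$ to the degree. Let $\eta$ be $B$-central. It has degree $0$, and $L_j\eta=\sigma^{n_j}[x_j,\eta]$ for $j>0$. Therefore
\begin{equation}\label{eq:L}
\norm{L\eta}^2=\frac1{2r}\sum_{j\in J}\norm{L_j\eta}^2\geq\frac12\md{\eta}_x^2.
\end{equation}
Expansions in base $5$ with digits in $\{-2,\dots,2\}$ are unique. So, for $l\neq-j$, the residue of $n_l+n_j$ modulo $k$ is non-zero and determines $(l,j)$ up to order. In the sum $\sum_{l,j}L_lL_j\eta$, each non-zero degree thus occurs at most twice, and degree $0$ occurs $2r$ times. By Cauchy--Schwarz in each degree,
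\begin{align*}
\norm{L^2\eta}^2&\leq\frac1{4r^2}\Big(2\sum_{l,j\in J}\norm{L_lL_j\eta}^2+2r\sum_{j\in J}\norm{L_{-j}L_j\eta}^2\Big)\\
&\leq\frac6r\sum_{j\in J}\norm{L_j\eta}^2=12\norm{L\eta}^2.
\end{align*}
Since $\md{e^{it}-1-it}\leq t^2/2$ for real $t$, it follows that
$$\norm{[v,\eta]}=\big\|e^{iL/4}\eta-\eta\big\|\geq\frac14\norm{L\eta}-\frac1{32}\norm{L^2\eta}\geq\frac18\norm{L\eta}.$$
Together with \eqref{eq:L}, this gives $\md{\eta}_x\leq12\norm{[v,\eta]}$.

Now let $\xi$ be arbitrary, let $\eta=P_B\xi$, and let $b$ be an expanding pair of $B$. Then
$$\md{\xi}_x\leq2\norm{\xi-\eta}+12\big(\norm{[v,\xi]}+2\norm{\xi-\eta}\big)\leq26\kappa\md{\xi}_b+12\norm{[v,\xi]}.$$
Take $w=(b_1,b_2,v)$ and $C_1=\sqrt3(26\kappa+12)$.
\end{proof}

\subsection{Step 2: restoring the gap}

The next lemma is the derandomized squaring of Rozenman and Vadhan \cite{RV05}, applied to a unitary representation (see also \cite{JMRW22}).

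\begin{lemma}\label{lem:square}
For $0<\gamma\leq1$ and $\delta>0$, there is an integer $K=K(\gamma,\delta)$ with the following property. If an $n$-tuple $u$ of unitaries satisfies $\gamma(u)\geq\gamma$ on a bimodule, then some $Kn$-tuple $v$ of unitaries satisfies $\norm{T_v}\leq\delta$.
\end{lemma}

\begin{proof}
For every $\mu>0$, there is $d$ such that, for every $m$, some $d$-regular multigraph on $m$ vertices has a normalized adjacency matrix $A$ within $\mu$, in operator norm, of the projection onto the constants. Indeed, one may add loops to a family of expanders of fixed degree and take a fixed power \cite{HLW06}.

Given an $m$-tuple $w$ of unitaries, let $w'$ be the $dm$-tuple of products $w_aw_b$ indexed by the oriented edges $(a,b)$. For unit vectors $\xi,\eta\in\Hc_0$,
$$\langle T_{w'}\xi,\eta\rangle=\frac1m\sum_{a,b}A_{ab}\langle w_b\xi w_b^*,w_a^*\eta w_a\rangle.$$
Replacing $A_{ab}$ by $1/m$ changes this expression by at most $\mu$ and gives $\langle T_w^2\xi,\eta\rangle$. Hence $\norm{T_{w'}}\leq\norm{T_w}^2+\mu$.

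Start from $w=u^\circ$, for which $\norm{T_w}\leq\theta:=1-\gamma^2/4$. Choose $t$ such that $\theta^{2^t}<\delta$. Then choose $\mu$ so small that the $t$-th iterate of $s\mapsto s^2+\mu$ sends $\theta$ below $\delta$. After $t$ steps we obtain the required tuple, with $K=4d^t$.
\end{proof}

\subsection{Step 3: tuples which are not split}

\begin{lemma}\label{lem:cut}
For all $r$, $k$ and $0<\e<1$, there is $\gamma>0$ with the following property. If some $r$-tuple $x$ of contractions in $\M$ is not $(k,\e)$-split, then some $(2r+2)$-tuple $u$ of unitaries satisfies $\gamma(u)\geq\gamma$ on $L^2(\M)$.
\end{lemma}

\begin{proof}
Put $\alpha=\e^2/4$ and $\beta=\e^2/(8k)^2$. For a unital abelian von Neumann subalgebra $A\subset\M$, define
$$\partial(A):=\norm{x-E_{A'\cap\M}(x)}_2^2,\qquad s(A):=\sum_{q\text{ atom of }A}\tau(q)^2,$$
where the conditional expectation is applied to each entry of $x$. Consider the algebras such that
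\begin{equation}\label{eq:zorn}
\partial(A)\leq\alpha(1-s(A)).
\end{equation}
The scalars are one of them. If $A$ is generated by an increasing family $(A_i)$, then $\partial(A)=\sup_i\partial(A_i)$ and $s(A)\leq s(A_i)$ for all $i$. By Zorn's lemma, we may fix a maximal $A$ satisfying \eqref{eq:zorn}.

\emph{The algebra $A$ has an atom of trace greater than $\beta$.} Otherwise, there are projections $0=f_0\leq\dots\leq f_k=1$ in $A$ with $\md{\tau(f_a)-a/k}\leq\beta$. Refine this chain in $\M$ so that it contains projections $f'_a$ of trace exactly $a/k$. Put $p_a=f_a-f_{a-1}$ and $p'_a=f'_a-f'_{a-1}$, so that $\norm{p_a-p'_a}_2\leq2\sqrt\beta$. Then
$$\Big\|x-\sum_ap'_axp'_a\Big\|_2\leq\Big\|x-\sum_ap_axp_a\Big\|_2+4k\sqrt\beta\leq\sqrt{\partial(A)}+\frac\e2\leq\e,$$
which contradicts the hypothesis.

\emph{A spectral gap in a corner.} Let $q$ be such an atom and put $y_j=qx_jq$. We keep the trace $\tau$ on $q\M q$, without normalizing it. Adjoining a projection $0\neq p<q$ to $A$ increases $\partial$ by $\md{p}_y^2$ and decreases $s$ by $2\tau(p)\tau(q-p)$. By maximality, $\md{p}_y^2\geq2\alpha\tau(p)\tau(q-p)$. In particular,
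\begin{equation}\label{eq:cheeger}
\md{p}_y^2\geq\alpha\beta\,\tau(p)\quad\text{whenever }p\leq q\text{ and }\tau(p)\leq\tau(q)/2.
\end{equation}
We now follow the usual proof of Cheeger's inequality. Let $f=\sum_at_ae_a$, where the $t_a$ are real and the $e_a$ are finitely many projections with sum $q$. Put $m_{ab}=\frac1r\sum_j\norm{e_ay_je_b}_2^2$. Then
$$\md{f}_y^2=\sum_{a,b}m_{ab}(t_a-t_b)^2,\qquad\sum_bm_{ab}\leq\tau(e_a),\qquad\sum_am_{ab}\leq\tau(e_b).$$
Suppose first that $f\geq0$ and that its support has trace at most $\tau(q)/2$. Integrating \eqref{eq:cheeger} over the projections $1_{(t,\infty)}(f^2)$, $t>0$, and using Cauchy--Schwarz, we get
$$\alpha\beta\norm{f}_2^2\leq\sum_{a,b}m_{ab}\md{t_a^2-t_b^2}\leq2\md{f}_y\norm{f}_2.$$
For general $f$, apply this to the positive and negative parts $f_\pm$ of $f-\lambda q$, where $\lambda$ is a median of $f$. Since $\md{f_+}_y^2+\md{f_-}_y^2\leq\md{f}_y^2$, we obtain $\dist(f,\Cb q)\leq\frac2{\alpha\beta}\md{f}_y$.

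Let $v$ be a $2r$-tuple of unitaries of $q\M q$ satisfying \eqref{eq:unitaries}. The square of $\md{\cdot}_v$ is additive over real and imaginary parts. Hence, by density,
\begin{equation}\label{eq:corner}
\dist(\xi,\Cb q)\leq\frac4{\alpha\beta}\md{\xi}_v\quad\text{for all }\xi\in L^2(q\M q).
\end{equation}

\emph{Passing to $\M$.} Put $\ell=\lceil1/\beta\rceil$ and choose a unital subalgebra $B\cong M_\ell(\Cb)$ with $e_{11}\leq q$. Let $b$ be an expanding pair of $B$ and let $\tilde v_j=v_j+1-q$. Take $\xi\in L^2(\M)$ of trace zero and set $\eta=P_B\xi$. Let $\lambda q$ be the point of $\Cb q$ closest to $q\eta q$. Since $\eta$ has trace zero and commutes with $B$, \eqref{eq:entries} and \eqref{eq:corner} give
$$\norm{\eta}\leq\norm{\eta-\lambda}=\sqrt\ell\norm{e_{11}(\eta-\lambda)e_{11}}\leq\frac{4\sqrt\ell}{\alpha\beta}\md{q\eta q}_v\leq\frac{4\sqrt\ell}{\alpha\beta}\md{\eta}_{\tilde v}.$$
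Consequently,
$$\norm{\xi}\leq\kappa\md{\xi}_b+\frac{4\sqrt\ell}{\alpha\beta}\big(\md{\xi}_{\tilde v}+2\kappa\md{\xi}_b\big),$$
and the tuple $u=(\tilde v,b)$ has the required property.
\end{proof}

This recovers two classical facts, with no separability assumption.

\begin{cor}\label{cor:Gamma}
A II$_1$ factor $\M$ is full if and only if $L^2(\M)$ has a spectral gap. If $\M$ has property $\Gamma$, then every tuple of contractions is $(k,\e)$-split for all $k$ and $\e>0$.
\end{cor}

\begin{proof}
Property $\Gamma$ excludes a spectral gap, so the second assertion follows from Lemma \ref{lem:cut}. Conversely, if there is no spectral gap, then every tuple is $(2,\e)$-split for every $\e$. The unitaries $p_1-p_2$ then witness property $\Gamma$.
\end{proof}

\begin{lemma}\label{lem:coarse}
For every tuple $u$ of unitaries, the value of $\gamma(u)$ on the coarse bimodule is at least its value on $L^2(\M)$.
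\end{lemma}

\begin{proof}
The ring $\M$ is simple with centre $\Cb$, so the algebraic tensor product $\M\odot\M^{\op}$ is simple. Its natural homomorphism to the Calkin algebra of $L^2(\M)$ is therefore injective. Thus the essential norm is a $C^*$-norm on $\M\odot\M^{\op}$, and it dominates the minimal one. The minimal norm of $T_{u^\circ}$ is its norm on the coarse bimodule, and its essential norm is at most its norm on $L^2(\M)\ominus\Cb$. We conclude by \eqref{eq:lazy}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bound}]
Let $\e$ be given by Lemma \ref{lem:error} for the value $1/3$. Fix, in this order, the universal constants
$$\gamma_0=\frac1{6(C_1+4\kappa)},\qquad K=K(\gamma_0,1/2),\qquad r=10K+1,\qquad k=5^{r+1}.$$
We claim that, for a universal $\gamma_1\in(0,1]$, there is a tuple $u$ of at most $2r+2$ unitaries with $\gamma(u)\geq\gamma_1$ on $\Hc(\M)$. If some $r$-tuple of contractions is not $(k,\e)$-split, this follows from Lemmas \ref{lem:cut} and \ref{lem:coarse}.

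Assume then that all such tuples are $(k,\e)$-split. By \eqref{eq:T}, $\norm{T_u}\leq1/2$ implies $\gamma(u)\geq1$. Since $\Hc(\M)$ has a spectral gap, Lemma \ref{lem:square} shows that tuples with $\gamma(u)\geq1$ exist. Choose one of minimal length $n$, and suppose that $n\geq r$.

Put $m=\lceil n/r\rceil$, so that $mr\leq2n$. Complete $u$ by copies of $1$ to an $mr$-tuple, for which $\gamma(u)\geq2/3$, and divide it into $m$ groups of length $r$. Replace each group by its block diagonal approximation, using a separate partition for each group. We obtain a tuple $x$ of contractions with $\norm{u-x}_2\leq\e$. Lemma \ref{lem:pack}, applied to each group, provides a $3m$-tuple $w$ of unitaries such that $\md{\xi}_x\leq C_1\md{\xi}_w$. Lemma \ref{lem:error}, applied to $u-x$, provides a pair $b$. For every unit vector $\xi\in\Hc(\M)_0$,
$$\frac23\leq\md{\xi}_u\leq\md{\xi}_x+\md{\xi}_{u-x}\leq C_1\md{\xi}_w+4\kappa\md{\xi}_b+\frac13.$$
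Let $w'$ be the $5m$-tuple consisting of $w$ and $m$ copies of $b$. Both $\md{\xi}_w$ and $\md{\xi}_b$ are at most $2\md{\xi}_{w'}$, so $\gamma(w')\geq\gamma_0$. Lemma \ref{lem:square} now produces a tuple with gap at least $1$ and of length
$$5mK\leq\frac{10K}{r}\,n<n.$$
This contradicts minimality. Hence $n<r$, and the claim is proved.

A last application of Lemma \ref{lem:square} gives a tuple $u$ with $\norm{T_u}\leq\delta$, of length at most $n'=(2r+2)K(\gamma_1,\delta)$. Repeating a tuple does not change $T_u$, so we may take $n(\delta)=n'!$.
\end{proof}

\section{Proof of the main theorems}\label{sec:main}

\begin{lemma}\label{lem:two}
For every $n$, there is a constant $D_n$ with the following property. Let $\M=B\otimes\N$ with $B=M_{n+2}(\Cb)$, and let $g$ be an $n$-tuple of unitaries of $\N$. Then there is a pair $u$ of unitaries of $\M$ such that, in every $\M$-bimodule,
$$\norm{\xi-P_B\xi}+\md{P_B\xi}_g\leq D_n\md{\xi}_u.$$
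\end{lemma}

\begin{proof}
Put $\ell=n+2$ and consider the self-adjoint contractions
$$X=\frac1\ell\sum_{a=1}^\ell a\,e_{aa},\qquad Y=\frac1\ell\Big(\sum_{a=2}^\ell(e_{1a}+e_{a1})+\sum_{j=1}^n(e_{2,j+2}\,g_j+e_{j+2,2}\,g_j^*)\Big).$$
Let $u_1,u_2$ be unitaries with real parts $X,Y$. Each $e_{aa}$ is a polynomial in $X$. Moreover, $e_{1a}=\ell e_{11}Ye_{aa}$ and $e_{a1}=\ell e_{aa}Ye_{11}$ for $a\geq2$, and $g_j=\ell\sum_ae_{a2}Ye_{j+2,a}$. Thus the $e_{ab}$ and the $g_j$ are polynomials in $X,Y$ whose coefficients depend only on $n$. By the Leibniz rule, their commutators with $\xi$ have norm at most $D\md{\xi}_u$, where $D$ depends only on $n$. Lemma \ref{lem:expander} then bounds $\norm{\xi-P_B\xi}$, and $\md{P_B\xi}_g\leq\md{\xi}_g+2\norm{\xi-P_B\xi}$.
\end{proof}

\begin{lemma}\label{lem:wide}
Assume that $\Hc(\M)$ has a spectral gap. For all integers $d\geq4$ and $s\geq1$, there is a $d^s$-tuple $u$ of unitaries such that
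$$\norm{T_u}\leq(s+2)\big(2/\sqrt d\big)^{s-1}.$$
\end{lemma}

\begin{proof}
Put $\lambda=2/\sqrt d$, $\delta=\lambda^{s-1}/s^2$ and $n=n(\delta)$. We first choose some matrices, without reference to $\M$. Let $k$ be a multiple of $n$ and let $p_1,\dots,p_n\in M_k(\Cb)$ be projections of trace $1/n$ with sum $1$. Let $U_{t,i}$, for $1\leq t\leq s$ and $1\leq i\leq d$, be independent Haar distributed unitaries in $M_k(\Cb)$. For distinct members $V_1,\dots,V_m$ of this family, with $0\leq m\leq s$, and for $\jb=(j_0,\dots,j_m)$, set
$$c_{\jb}=p_{j_0}V_1p_{j_1}\cdots V_mp_{j_m}.$$
Integrating successively over $V_m,\dots,V_1$ shows that $\tr(c_{\jb}c_{\jb'}^*)$ has expectation $n^{-m-1}1_{\jb=\jb'}$. It converges to this value in probability as $k\to\infty$, by asymptotic freeness \cite{Voi91}. Using also \eqref{eq:BC}, we may fix $k$ and a realization such that:
\begin{itemize}
\item for each $t$, the operator $\frac1d\sum_i\Ad U_{t,i}$ has norm at most $\lambda$ on the matrices of trace zero,
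\item for each choice of $V_1,\dots,V_m$, we have $\sum_{\jb,\jb'}\md{\tr(c_{\jb}c_{\jb'}^*)-n^{-m-1}1_{\jb=\jb'}}\leq\delta$.
\end{itemize}

Now write $\M=B\otimes\N$ with $B=M_k(\Cb)$. Since $\Hc(\N)$ has a spectral gap, Proposition \ref{prop:bound} gives an $n$-tuple $g$ of unitaries of $\N$ with $\norm{T_g}\leq\delta$. It is essential here that $n$ was chosen before $k$. Put $W=\sum_jp_j\otimes g_j$ and let $u$ consist of the $d^s$ unitaries
$$U_{1,i_1}WU_{2,i_2}W\cdots WU_{s,i_s}.$$
On $\Hc(\M)_0$, write $G=\Ad W$, $P=P_B$ and $A_t=\frac1d\sum_i\Ad U_{t,i}$. Then
$$T_u=A_1GA_2G\cdots GA_s,\qquad A_t=P+Q_t,\qquad\norm{Q_t}\leq\lambda.$$

We claim that, for $t<t'$,
\begin{equation}\label{eq:return}
\norm{PGA_{t+1}G\cdots A_{t'-1}GP}\leq2\delta.
\end{equation}
This operator is an average of operators $P(\Ad Z)P$, where $m=t'-t-1$ and
$$Z=WV_1W\cdots V_mW=\sum_{\jb}c_{\jb}\otimes g_{\jb},\qquad g_{\jb}=g_{j_0}\cdots g_{j_m}.$$
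For $\eta$ in the range of $P$, we have $P(Z\eta Z^*)=\sum_{\jb,\jb'}\tr(c_{\jb}c_{\jb'}^*)\,g_{\jb}\eta g_{\jb'}^*$. This vector is within $\delta\norm{\eta}$ of $T_g^{m+1}\eta$, which proves \eqref{eq:return}.

Expand $T_u$ using $A_t=P+Q_t$. The term containing no $P$ has norm at most $\lambda^s$. Each of the $s$ terms containing exactly one $P$ has norm at most $\lambda^{s-1}$. Group the other terms according to the positions $t<t'$ of the first and last $P$. The sum of one group is the operator in \eqref{eq:return}, multiplied on each side by a contraction. Hence
$$\norm{T_u}\leq\lambda^s+s\lambda^{s-1}+s^2\delta\leq(s+2)\lambda^{s-1}.$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
For (1), put $n=n(1/2)$ and write $\M=B\otimes\N$ with $B=M_{n+2}(\Cb)$. Proposition \ref{prop:bound} gives an $n$-tuple $g$ with $\gamma(g)\geq1$ on $\Hc(\N)$. For $\xi\in\Hc(\M)_0$, we then have $\norm{P_B\xi}\leq\md{P_B\xi}_g$. So the pair given by Lemma \ref{lem:two} satisfies $\gamma(u)\geq1/D_n$.

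For (2), let $d=\lceil e^{\sqrt{\log N}}\rceil+3$ and $s=\lfloor\log N/\log d\rfloor$, so that $s\leq\sqrt{\log N}$. For each $0\leq t\leq s$, there is a $d^t$-tuple $v$ with
$$d^t\norm{T_v}\leq4^td^{(t+1)/2}.$$
This is trivial for $t=0$ and follows from Lemma \ref{lem:wide} otherwise. Write $N$ in base $d$ and concatenate the corresponding numbers of copies of these tuples. The resulting $N$-tuple $u$ satisfies
$$N\norm{T_u}\leq d\sum_{t=0}^s4^td^{(t+1)/2}\leq2d^{3/2}4^s\sqrt N\leq\sqrt Ne^{C\sqrt{\log N}}$$
for a universal constant $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{central}]
If $\M$ is full, take $\Phi=\tau$ and apply Theorem \ref{full}. Suppose that $\M$ has property $\Gamma$. By linearity, we may assume that $F$ is a tuple $a$ of unitaries. Let $\Phi=T_{a^\circ}^m$, viewed as a map on $\M$. By \eqref{eq:lazy},
$$\md{\Phi(x)}_a^2=4\langle(1-T_{a^\circ})T_{a^\circ}^{2m}x,x\rangle\leq\frac2m\norm{x}_2^2,$$
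so the first inequality of the theorem holds for $m$ large. Fix such an $m$. We have $\Phi=T_w$, where $w$ lists the products of $m$ entries of $a^\circ$. Thus $\norm{x-\Phi(x)}_2\leq\md{x}_w$.

Write $\M=B\otimes\N$ with $B=M_7(\Cb)$, and let $z$ be the tuple of all matrix entries of the elements of $w$. The bimodule $L^2(\N)$ has no spectral gap, since $L^2(\M)$ has none. By Corollary \ref{cor:Gamma}, $z$ is $(k,\e)$-split in $\N$ for all $k$ and $\e$. Lemmas \ref{lem:error} and \ref{lem:pack} therefore give a $5$-tuple $g$ of unitaries of $\N$ such that
$$\md{\eta}_z\leq2(C_1+4\kappa)\md{\eta}_g+\frac\delta{\sqrt7}\norm{\eta}\quad\text{for all }\eta\in L^2(\N).$$
By \eqref{eq:entries}, $\md{x}_w\leq2\norm{x-P_Bx}_2+\sqrt7\md{P_Bx}_z$. We conclude by Lemma \ref{lem:two} with $n=5$.
\end{proof}

In the last two proofs, we write the second inequality of Theorem \ref{central} as
\begin{equation}\label{eq:Phi}
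\norm{x-\Phi(x)}_2\leq C_2\md{x}_u+\delta\norm{x}_2,
\end{equation}
where $C_2$ is universal.

\begin{proof}[Proof of Corollary \ref{cor:test}]
For (1), let $A\subset\M$ be a finite-dimensional unital $*$-subalgebra. The $A$-bimodule $L^2(A)$ embeds in $L^2(A)\otimes L^2(A)\subset L^2(\M)\otimes L^2(\M)$. Let $\xi$ be the image of $1$. It is $A$-central. For $x\in\M$, we have $\langle x\xi,\xi\rangle=\langle E_A(x)\xi,\xi\rangle=\tau(x)$, and similarly on the right. So a pair $u$ lying within $\e_0$ of $A$ satisfies $\md{\xi}_u\leq2\e_0$. If this applies to every pair and $\e_0$ is small, Theorem \ref{thm:main2} shows that the coarse bimodule has no spectral gap. Hence $\M$ is hyperfinite \cite{Con76}.

Assertion (2) follows from Theorem \ref{full}.

For (3), suppose that $\M$ is not McDuff. Then $\M'\cap\M^\omega$ is abelian \cite{McD70}. So there are a finite set $F$ and $0<\delta\leq1/8$ such that any two contractions commuting with $F$ up to $\delta$ have a commutator of $2$-norm at most $1/2$. Apply this to $\Phi(x)$ and $\Phi(y)$, where $\Phi$ and $u$ are given by Theorem \ref{central}. By \eqref{eq:Phi}, all contractions $x,y\in\M$ satisfy
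\begin{equation}\label{eq:McDuff}
\norm{[x,y]}_2\leq1+2C_2\big(\md{x}_u+\md{y}_u\big).
\end{equation}
The left-hand side equals $2$ for anticommuting unitaries, so any $\e_0<1/(4C_2)$ is suitable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ultra}]
The inequality of Theorem \ref{full}(1) and inequality \eqref{eq:McDuff} involve two unitaries and universal constants. They therefore pass to ultraproducts, which proves (1).

For (2), let $\mathcal Z$ be the unit ball of $\M'\cap\M^\omega$ and $\mathcal B$ that of $\M^\omega$. Let $\psi:\mathcal B\to\mathbb R$ be given by a formula of continuous logic with parameters in $\M^\omega$, and assume that $\psi$ is $3$-Lipschitz for $\norm{\cdot}_2$. We claim that
\begin{equation}\label{eq:quantifier}
\inf_{y\in\mathcal Z}\psi(y)=\sup_{u\in\U(\M)^2}\ \inf_{y\in\mathcal B}\big(\psi(y)+3C_2\md{y}_u\big).
\end{equation}
Denote the right-hand side by $S$. Since $\md{\cdot}_u$ vanishes on $\mathcal Z$, the left-hand side is at least $S$. Conversely, given $F$ and $\delta$, take $u$ and $\Phi$ from Theorem \ref{central}. Both inequalities of that theorem extend to $\M^\omega$. Choose $y\in\mathcal B$ with $\psi(y)+3C_2\md{y}_u\leq S+\delta$. Then $\Phi(y)$ is a contraction which commutes with $F$ up to $\delta$, and $\psi(\Phi(y))\leq S+4\delta$ by \eqref{eq:Phi}. As $\M$ is separable for $\norm{\cdot}_2$, countable saturation of $\M^\omega$ gives an element of $\mathcal Z$ at which $\psi\leq S$. This proves \eqref{eq:quantifier}.

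Put $\varphi(x,y)=\norm{x-\tau(x)}_2-\norm{[x,y]}_2$, which is $3$-Lipschitz in each variable on $\mathcal B$. In a finite factor, $\tau(x)$ lies in the closed convex hull of the unitary conjugates of $x$. Hence $\M'\cap\M^\omega$ is a factor if and only if $\sup_{x\in\mathcal Z}\inf_{y\in\mathcal Z}\varphi(x,y)\leq0$. Apply \eqref{eq:quantifier} to the infimum over $y$, exchange the suprema over $x$ and $u$, and apply \eqref{eq:quantifier} with reversed signs to the supremum over $x$. By {\L}o\'s's theorem, we obtain
$$\sup_{x\in\mathcal Z}\inf_{y\in\mathcal Z}\varphi(x,y)=\sup_u\inf_v\sup_x\inf_y\big(\varphi(x,y)+3C_2\md{y}_u-3C_2\md{x}_v\big),$$
where, on the right, $u,v$ range over $\U(\M)^2$ and $x,y$ over the unit ball of $\M$. The right-hand side has the same value in $\M$ as in any of its ultrapowers. It therefore has the same value in $\M$ and in $\N$.
\end{proof}

\end{document}
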